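\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\le{\leqslant}\def\ge{\geqslant}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathscr A}
\newcommand{\B}{\mathscr B}

\begin{document}
\title[Smooth Weyl sums and fractional parts]{Smooth Weyl sums and the fractional part of $\alpha n^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be large, let $\alpha$ be irrational and let $\beta$ be real. We show that $\|\alpha n^k-\beta\|<n^{-1/(3.95k)}$ for infinitely many $n$. The exponent exceeds $1/(4k)$, which is the most that the established bilinear method can deliver even from the conjectured mean values of smooth Weyl sums. We also bound these sums by $P^{1-1/(6.6k)}$ on the classical minor arcs.
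\end{abstract}
\maketitle

\section{Introduction}
For large $k$, the distribution of $\alpha n^k$ modulo one is studied by means of exponential sums over smooth numbers. Write $\A(P,R)$ for the set of positive integers up to $P$ with no prime factor larger than $R$, let $e(z)=\mathrm e^{2\pi\mathrm iz}$, and put
\[
f(\alpha;P,R)=\sum_{x\in\A(P,R)}e(\alpha x^k).
\]
When $t$ is even, let $\Delta_t$ be the least \emph{admissible exponent}. This is the least real number such that, for every $\varepsilon>0$ and some $\eta>0$, one has
\[
\int_0^1|f(\alpha;P,R)|^t\,\mathrm d\alpha\ll P^{t-k+\Delta_t+\varepsilon}\qquad(2\le R\le P^\eta).
\]
It is non-increasing in $t$, and $\max\{k-t/2,0\}\le\Delta_t\le k$. The main conjecture in the subject is that the lower bound is the truth.

Let $\|\theta\|$ be the distance from $\theta$ to the nearest integer. Heath-Brown \cite{HB88} showed that for irrational $\alpha$ the inequality $\|\alpha n^k-\beta\|<n^{-\rho}$ has infinitely many solutions with $\rho$ of order $1/k$, and Wooley \cite{W93} reached $\rho=1/(9.028k)$. Their bilinear method supplies any exponent smaller than
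\begin{equation}\label{1.1}
\tau(k)=\max_{t\ \mathrm{even}}\frac{k-2\Delta_t}{t^2}.
\end{equation}
One has $\tau(k)\le1/(4k)$, with equality under the main conjecture. Our principal result passes this limit unconditionally.

\begin{theorem}\label{thm1.1}
Let $k$ be sufficiently large, let $\alpha$ be irrational, and let $\beta$ be real. Then there are infinitely many natural numbers $n$ with
\[
\|\alpha n^k-\beta\|<n^{-1/(3.95k)}.
\]
\end{theorem}

There are companion estimates that are uniform in $\alpha$. Let $\mathfrak n$ consist of the real $\alpha$ for which $\|q\alpha\|>P^{1-k}$ whenever $1\le q\le P$.

\begin{theorem}\label{thm1.2}
Let $k$ be sufficiently large. There is an $\eta>0$ such that, for $2\le R\le P^\eta$,
\[
\sup_{\alpha\in\mathfrak n}|f(\alpha;P,R)|\ll P^{1-1/(6.6k)}.
\]
Moreover, when $N$ is large in terms of $k$, every real $\alpha$ satisfies
\[
\min_{1\le n\le N}\|\alpha n^k\|\le N^{-1/(6.6k)}.
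\]
\end{theorem}

Br\"udern and Wooley \cite{BW} obtained these conclusions with $\log k+8.02113$ in place of $6.6$. Chow and Dietmann \cite{CD} have since proved nearly optimal mean value estimates at an order linear in $k$. Building on this, Davidson \cite{D} established the second conclusion with $11.25$ in place of $6.6$, and the number of variables needed in Waring's problem has been lowered to about $6.2k$ in \cite{DW}. Our theorems depend on the following moment estimates.

\begin{theorem}\label{thm1.3}
Let $k$ be sufficiently large and let $t$ be even. Then
\[
\Delta_t\le k/4\quad(t\ge1.627k),\qquad \Delta_{2k}\le0.149k,\qquad \Delta_t\le1/k\quad(t\ge3.948k).
\]
\end{theorem}

By Cauchy's inequality, the middle estimate shows that $\gg X^{0.85}$ integers up to $X$ are sums of $k$ positive $k$th powers. We do not compute how large $k$ must be. We also stress that the exponents in Theorems \ref{thm1.1} and \ref{thm1.2} remain of order $1/k$, whereas Heilbronn's conjecture predicts that $\min_{n\le N}\|\alpha n^k\|\ll N^{\varepsilon-1}$.

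The passage from moments to Theorem \ref{thm1.1} occupies \S7. If no $\alpha n^k$ is close to $\beta$, then the points $\alpha u^k$ are shown to be already well separated at a coarse scale. The mean value estimate then need only be applied to a very short factor of $n$. Magnifying clusters in a multiplicative orbit is an idea of Furstenberg \cite{F}, made quantitative in \cite{BLMV}.

Theorem \ref{thm1.3} is proved in \S\S2--6. As in Vaughan's iterative method \cite{V89}, we extract a factor $m$ from the variable of summation. Following Chow and Dietmann, we count the large values of the sum on the fibres of $\alpha\mapsto m^k\alpha$. Their count is by the Hal\'asz--Montgomery method, which we retain in Lemma \ref{lem6.2}. Elsewhere we use an additional observation: the sum correlates with its own part over multiples of $m$, and that part is constant on the fibres. After three applications, the sum is found to correlate with a product of three functions, each of which ignores one of three fibres. Such a correlation can be excluded by much weaker estimates for exponential sums.

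Implicit constants may depend on $k$ and $\varepsilon$, except where $k$ itself tends to infinity. We write $\E$ for an average over a finite set, $|E|$ for cardinality or Lebesgue measure, and $f_\B(\alpha)=\sum_{x\in\B}e(\alpha x^k)$. The notation $X\lessapprox Y$ means $X\le P^{o(1)}Y$, along a sequence that will be specified.

\section{Exponential sums to powerful moduli}
Put $A_n=n+2/(n+2)$ for $n\ge2$, and define
\[
\sigma(A)=\begin{cases}
1-A/2,&0\le A\le3/2,\\
(3-A)/6,&3/2\le A\le5/2,\\
\min\{1,n+1-A\}/(n(n+1)),&A_{n-1}\le A\le A_n,\ n\ge3.
\end{cases}
\]
This function is continuous and non-increasing, and $\sigma(A)\ge(A+3/2)^{-2}$. The next lemma combines arithmetic forms of van der Corput's second and third derivative tests with one of Heath-Brown's derivative test \cite{HB17}. Closely related estimates are used in \cite{CD,D,DW}.

\begin{lemma}\label{lem2.1}
Let $k\ge10$, and let $u\le P$ be squarefree with no prime factor up to $k$. Suppose that $q\mid u^k$, $q\nmid u$, $(a,q)=1$ and $q\le P^A$, where $A\le k/2$. Then
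\[
S=\sum_{\substack{x\le P\\(x,u)=1}}e(ax^k/q)\ll u^2P^{1-\sigma(A)+\varepsilon}.
\]
\end{lemma}

\begin{proof}
We prove the bound for sums over any subinterval of $[1,P]$. By M\"obius inversion we may suppose that $u$ is the radical of $q$. We may also take $q=P^A$.

Let $\Phi\in\Z[x]$ be congruent modulo $u$ to $cx^l$, where $(c,q)=1$ and $2\le l\le k$. Let $r$ be least with $q\mid r^2$, so that $r^2\le qu$. In the sum of $e((\Phi(x)+nx)/q)$ over reduced residues, substitute $x=y+rz$. The sum over $z$ vanishes unless $\Phi'(y)+n\equiv0\pmod{q/r}$. This is impossible for $n=0$. In general it confines $y$ to at most $u$ classes modulo $q/r$, by Hensel's lemma, and so the complete sum is at most $ur$. Completion now gives, for any interval $I$,
\begin{equation}\label{2.1}
\sum_{x\in I,\ (x,u)=1}e(\Phi(x)/q)\ll u^{3/2}q^{1/2}P^\varepsilon.
\end{equation}
By M\"obius inversion this holds for every modulus dividing $u^k$ but not $u$. The case $A\le3/2$ follows.

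When $3/2\le A\le5/2$, take $r$ least with $q\mid r^3$. Then $u\mid r$ and $r\le uq^{1/3}$. Cauchy's inequality over the classes modulo $r$ gives
\[
|S|^2\le r\sum_{|y|\le P/r}\Bigl|\sum_{x\in I_y,\ (x,u)=1}e(ary\Phi_y(x)/q)\Bigr|,
\]
with intervals $I_y$ and polynomials $\Phi_y\equiv kx^{k-1}\pmod u$. The denominator of $ry/q$ is at most $q^{2/3}$, and it divides $u$ for only $O(u)$ values of $y$. For the other values we use \eqref{2.1}. Hence $|S|^2\ll u^2P^{1+\varepsilon}q^{1/3}$, as required.

Finally, let $A_{n-1}\le A\le A_n$ with $n\ge3$. Put $w=n(n+1)$, take $r$ least with $q\mid r^{n+1}$, and let $H=\lceil Pq^{-1/(n+1)}\rceil$. Then
\[
u\mid r,\qquad r^{n+1}\le qu^n,\qquad P\le rH\ll uP,\qquad H\ll r.
\]
Let $W(\boldsymbol\alpha)$ be the largest modulus of a sum of $e(\alpha_1z+\dots+\alpha_nz^n)$ over a subinterval of $[1,H]$. Averaging over the shifts $x\mapsto x+rz$ yields
\[
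|S|\le H^{-1}\sum_{|x|\ll uP,\ (x,u)=1}W(\boldsymbol\alpha(x)),\qquad \alpha_j(x)=c_jx^{k-j}/q_j,
\]
where $q_j$ is the denominator of $r^j/q$ and $(c_j,q_j)=1$. Divide the torus into boxes with sides $H^{-1},\dots,H^{-n}$. By partial summation and Vinogradov's mean value theorem \cite{BDG,W19}, the sum of $\sup W^w$ over these boxes is $O(H^{w+\varepsilon})$.

Let $r_0$ be least with $u\mid r_0\mid r$ and $r/r_0<H^n$. Then $r_0\le u^2P^{\max\{0,A-n\}}$. H\"older's inequality gives
\begin{equation}\label{2.2}
S\ll P^\varepsilon(uP)^{1-2/w}(r_0N)^{1/w},
\end{equation}
where $N$ counts the pairs $x\equiv x'\pmod{r_0}$ with $\boldsymbol\alpha(x)$ and $\boldsymbol\alpha(x')$ in the same box.

Since $q_n\mid r$, the denominator of $\alpha_n(x)-\alpha_n(x')$ for such a pair divides $r/r_0$. This difference therefore vanishes modulo one. As $x\equiv x'\pmod u$, it follows that $x'=x+q_ny$, and here $y\ll u^{n+1}H$ because $q_n\ge r/u^n$. Put $s=q_{n-1}/q_n$, so that $r/u^n\le s\le r$. Then
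\[
\alpha_{n-1}(x')-\alpha_{n-1}(x)=c_{n-1}y\Phi_y(x)/s,\qquad\Phi_y\equiv(k-n+1)x^{k-n}\pmod u.
\]
On reduced residues modulo $s/(s,y)$, the polynomial $\Phi_y$ takes each value at most $u$ times. Thus each $y\ne0$ admits $O(u^2P(H^{1-n}+(s,y)/s))$ values of $x$. Summation gives $N\ll u^{2n+3}P^{1+\varepsilon}$, and \eqref{2.2} completes the proof.
\end{proof}

For $0\le h\le1$, define
\[
\psi(h)=\inf_{A\ge0}\,(hA+\sigma(A)),\qquad\Sigma(h)=2\int_h^1\frac{\mathrm dx}{\psi(x)}.
\]
Thus $\psi(h)$ is the infimum of $1$, of $\frac32h+\frac14$, and of the numbers $A_nh+1/((n+1)(n+2))$ with $n\ge2$. It is piecewise linear, and its first corners are as follows.
\[
\begin{array}{c|cccccc}
h&1/2&1/6&1/27&1/56&1/100&1/162\\\hline
\psi(h)&1&1/2&19/108&31/280&23/300&32/567
\end{array}
\]
Hence
\[
\tfrac12\Sigma(\tfrac1{162})=\tfrac12+\tfrac23\log2+\tfrac25\log\tfrac{54}{19}+\tfrac5{17}\log\tfrac{1330}{837}+\tfrac3{13}\log\tfrac{465}{322}+\tfrac7{37}\log\tfrac{4347}{3200}<1.65889.
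\]
The lower bound for $\sigma$ gives $\psi(2y^3)\ge3y^2(1-y)$. The integral of $1/\psi$ over $(0,1/162)$ is therefore at most $-2\log(1-324^{-1/3})<0.31471$. From this and direct integration, we have
\begin{equation}\label{2.3}
\Sigma(1/4)=1+\tfrac43\log\tfrac85<1.6267,\qquad\Sigma(0.149)<1.999,\qquad\Sigma(0)<3.9473.
\end{equation}

\section{A trilinear estimate}
In this section $k$ tends to infinity through some sequence, and $P=P(k)$ is so large that constants depending on $k$ are $P^{o(1)}$. Fix $\theta\in(0,1]$ and $b\ge0$ with $2b<\psi(\theta)$. Put $\delta=(\psi(\theta)-2b)/3$, and fix an integer $J$ with $\theta J\delta\ge2b+2\delta$.

A \emph{window} is a squarefree number $u$ with no prime factor up to $k$, together with divisors $d_1\mid d_2\mid\dots\mid d_J=u$ satisfying $d_j^k\le P^{j\delta}$. In particular $u=P^{o(1)}$. Write $G_j=d_j^{-k}\Z/\Z$. The \emph{$j$-cells} of a set $F\subseteq G_J$ are its non-empty intersections with the cosets of $G_j$. We call $F$ \emph{$\varepsilon$-rich} if each $j$-cell has at least $P^{\theta j\delta-\varepsilon}$ elements, for $1\le j\le J$. We call it \emph{rich} if it is non-empty and $o(1)$-rich.

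A union of $\varepsilon$-rich sets is $\varepsilon$-rich. Every set therefore has a largest $\varepsilon$-rich subset, its \emph{$\varepsilon$-core}. We shall use the following fact.
\begin{equation}\label{3.1}
\parbox{0.86\textwidth}{If $F$ is $\varepsilon$-rich, $F'\subseteq F$ and $|F'|\ge P^{-\varepsilon'}|F|$, then the $\varepsilon''$-core of $F'$ contains at least half of $F'$, provided that $P^{\varepsilon''}\ge2JP^{\varepsilon+\varepsilon'}$.}
\end{equation}
To see this, delete undersized cells from $F'$ until none remains. At most $|F|P^{\varepsilon-\theta j\delta}$ cosets of $G_j$ are involved. Each is emptied at most once, at a cost of fewer than $P^{\theta j\delta-\varepsilon''}$ elements.

\begin{lemma}\label{lem3.1}
Let $F_1,F_2,F_3$ be rich sets for windows $u_1,u_2,u_3$. Let $|c_x|\le1$, with $c_x=0$ unless $(x,u_1u_2u_3)=1$. Let $\phi_{il}$ be functions on $F_i\times F_l$ bounded by $1$. Then
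\begin{equation}\label{3.2}
\Bigl|\E_{\gamma\in F_1\times F_2\times F_3}\phi_{12}\phi_{13}\phi_{23}\sum_{x\le P}c_xe\bigl((\gamma_1+\gamma_2+\gamma_3)x^k\bigr)\Bigr|\lessapprox P^{1-b-\delta}.
\end{equation}
\end{lemma}

\begin{proof}
A \emph{$j$-block} of $\phi_{il}$ is its restriction to a product of two $j$-cells. We regard a block as an integral kernel for the uniform probability measures. Call $\phi_{il}$ \emph{$j$-normalised} if every row and column of every $j$-block has mean square at most $1$. Let $\|\phi_{il}\|_j$ be the largest singular value of any $j$-block. Any sub-sum of the singular value expansions of the blocks of a $j$-normalised function is again $j$-normalised. Also, a $j$-normalised function is $(j+1)$-normalised, and $\|\phi\|_{j+1}\le\|\phi\|_j$ by Cauchy's inequality.

Suppose that three functions are $j$-normalised, and that $\|\phi_{13}\|_j$ and $\|\phi_{23}\|_j$ are at most $\lambda$. Take $j$-cells $X_1,X_2,X_3$. Let $\sum_\nu s_\nu a_\nu(\gamma_1)b_\nu(\gamma_2)$ be the singular value expansion of $\phi_{12}$ on $X_1\times X_2$, and put $L=\sum s_\nu$. By Cauchy's inequality, the average in \eqref{3.2} taken over $X_1\times X_2\times X_3$ has modulus at most $(Q_1Q_2)^{1/2}$. Here
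\[
Q_1=\E_{\gamma_3}\sum_\nu s_\nu\sum_{\substack{x\le P\\(x,u_1)=1}}\bigl|\E_{\gamma\in X_1}a_\nu(\gamma)\phi_{13}(\gamma,\gamma_3)e(\gamma x^k)\bigr|^2,
\]
and $Q_2$ is defined symmetrically. Opening the square, we have
\[
Q_1=\E_{\gamma,\gamma'\in X_1}K(\gamma,\gamma')K'(\gamma,\gamma')\sum_{\substack{x\le P\\(x,u_1)=1}}e((\gamma-\gamma')x^k),
\]
where $K=\sum s_\nu a_\nu(\gamma)\overline{a_\nu(\gamma')}$ and $K'=\E_{\gamma_3}\phi_{13}(\gamma,\gamma_3)\overline{\phi_{13}(\gamma',\gamma_3)}$. These satisfy
\[
\E|K|^2\le1,\qquad\E|K'|^2\le\lambda^2,\qquad|K'|\le1,\qquad\E_\gamma K(\gamma,\gamma)=L.
\]
For each $\gamma$, there are at most $u_1$ points $\gamma'$ for which the denominator of $\gamma-\gamma'$ divides $u_1$. For these we use $2|K(\gamma,\gamma')|\le K(\gamma,\gamma)+K(\gamma',\gamma')$, and for the others we use Lemma \ref{lem2.1}. Thus
\begin{equation}\label{3.3}
Q_i\lessapprox P\bigl(L/|X_i|+\lambda P^{-\sigma(j\delta)}\bigr)\qquad(i=1,2).
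\end{equation}
The same holds after any permutation of the three indices.

Put $\lambda_j=\min\{1,P^{b+\delta-\theta j\delta}\}$. For $j=1,\dots,J$ in turn, we delete from the $j$-blocks of each of the three functions all terms with singular value exceeding $\lambda_j$. Throughout the $j$th stage, the functions are $j$-normalised and have $\|\cdot\|_j\le\lambda_{j-1}$. Nothing is deleted if $\lambda_j=1$. Otherwise a deleted part has $L\le1/\lambda_j=P^{\theta j\delta-b-\delta}$, while
\[
\lambda_{j-1}P^{-\sigma(j\delta)}\le P^{b+2\delta-\psi(\theta)}=P^{-b-\delta}.
\]
By \eqref{3.3}, each of the $3J$ deletions changes the average in \eqref{3.2} by $\lessapprox P^{1-b-\delta}$. To what remains we apply \eqref{3.3} with $j=J$ and $\lambda=\lambda_J$. Here $L\le|X_i|^{1/2}$ and $|X_i|\gtrapprox P^{2b+2\delta}$ for $i=1,2$, and the lemma follows.
\end{proof}

\section{Large values and chains of divisors}
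Let $\A^*(P,R)$ consist of the squarefree members of $\A(P,R)$ with no prime factor up to $k$. We first locate a level set that carries a given moment.

\begin{lemma}\label{lem4.1}
Let $t\ge4$ be even, let $\lambda=t-k+\Delta_t$, and let $\varepsilon>0$. For each sufficiently small $\eta>0$, there are arbitrarily large $P$ for which the following hold with $R=P^\eta$.
\begin{enumerate}
\item[(a)] If $P^{1/2}\le Q\le P$ and $\B\subseteq\A(Q,R)$, then $\int_0^1|f_\B|^t\,\mathrm d\alpha\le Q^\lambda P^\varepsilon$.
\item[(b)] There are $b\in[0,1]$ and $E\subseteq\mathbb R/\Z$ such that $|f_{\A^*(P,R)}|\ge P^{1-b}$ on $E$, and
\[
|E|\ge P^{\lambda-t(1-b)-\varepsilon},\qquad2b\le\Delta_{t-2}-\Delta_t+2\varepsilon.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows by orthogonality. For (b), we may suppose $\varepsilon$ small. Assume that the $t$th moment over $\A^*(P,P^\eta)$ is at most $P^{\lambda-\varepsilon/2}$ for all large $P$. The diagonal solutions force $\lambda-\varepsilon/2\ge t/2$. Write each smooth number as $cl^2y$, with $c$ a squarefree divisor of $k!$ and $y\in\A^*$. Apply Minkowski's inequality to the sum over $c$ and $l$, treating the terms with $P/(cl^2)<P^{\eta'/\eta}$ trivially. For small $\eta'$, this bounds the moment over $\A(P,P^{\eta'})$ by $O(P^{\lambda-\varepsilon/4})$, contrary to the minimality of $\Delta_t$.

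The moment over $\A^*$ thus exceeds $P^{\lambda-\varepsilon/2}$ for arbitrarily large $P$, and a dyadic dissection supplies $b$ and $E$. The bound for $2b$ follows by considering the contribution of $E$ to the moment of order $t-2$.
\end{proof}

For $T\ge1$, put $\nu(w)=\sum_{l\mid w,\,l>T}\mu(w/l)$. This vanishes for $w\le T$ and is bounded by the divisor function. Moreover,
\begin{equation}\label{4.1}
\sum_{w\mid n}\nu(w)=1_{n>T}.
\end{equation}

The next lemma concerns finitely many vectors $\mathbf v_a$ $(a\in\mathcal I)$ in a Hilbert space. Each carries a squarefree $R$-smooth label $m(a)\in(M,MR]$. We suppose that $M$ is large, that $(\log M)^2\le R$, that $2R\le T\le M$, and that $V=\|\sum\mathbf v_a\|>0$. Say that $a$ is \emph{linked at} a divisor $d$ of $m(a)$ if some $a'\in\mathcal I$ satisfies
\begin{equation}\label{4.2}
d\mid m(a'),\qquad(m(a),m(a'))\le dT,\qquad|\langle\mathbf v_a,\mathbf v_{a'}\rangle|\ge V^2/(8|\mathcal I|^2M^4).
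\end{equation}

\begin{lemma}\label{lem4.2}
There are a non-empty set $\mathcal J\subseteq\mathcal I$ with a common label $m$, and divisors $1=d_0\mid d_1\mid\dots\mid d_n\mid m$ with $d_{i+1}/d_i>T$ and $m/d_n\le TR$, with the following properties. Each step from $d_i$ to $d_{i+1}$ is marked as linked or unlinked. At a linked step, one has $d_{i+1}/d_i\le TR$, and every $a\in\mathcal J$ is linked at $d_i$. If $\Pi$ is the product of $d_{i+1}/d_i$ over the unlinked steps, then
\[
\Bigl\|\sum_{a\in\mathcal J}\mathbf v_a\Bigr\|\ge\frac{V\Pi^{1/2}}{mT(2R)^{n+1}}.
\]
\end{lemma}

\begin{proof}
We construct sets $\mathcal I=\mathcal I_0\supseteq\mathcal I_1\supseteq\cdots$, with all labels in $\mathcal I_i$ divisible by $d_i$. Let $V_i$ be the norm of the sum over $\mathcal I_i$. The construction will give $V_i\ge V(2R)^{-i}/d_i\ge V/d_i^2$. While $d_i\le M/T$, split $\mathcal I_i$ into the indices linked at $d_i$ and the rest. One of the two parts has a sum of norm at least $V_i/2$.

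If this is the linked part, choose for each of its indices a divisor $w\in(T,TR]$ of $m(a)/d_i$. For some $w$, the indices making that choice form a set $\mathcal I_{i+1}$ with $V_{i+1}\ge V_i/(2Rw)$.

Otherwise, expand the squared norm of the sum over the unlinked part. The pairs with $(m(a),m(a'))\le d_iT$ contribute at most $V_i^2/8$. Let $V(w)$ be the norm of the sum over the unlinked indices with $d_iw\mid m(a)$. By \eqref{4.1},
\[
V_i^2/8\le\sum_{T<w\le MR}|\nu(w)|V(w)^2.
\]
Since $\sum_{w\le MR}|\nu(w)|/w\le9R$, some $w$ has $V(w)\ge V_i/(2Rw^{1/2})$. Let $\mathcal I_{i+1}$ be the corresponding set.

In either case put $d_{i+1}=d_iw$. The process stops with $d_n>M/T$ and $V_n\ge V(2R)^{-n}\Pi^{1/2}/d_n$. At most $TR$ labels remain, and we choose the one contributing the largest norm.
\end{proof}

\section{The decrement in the admissible exponents}
\begin{theorem}\label{thm5.1}
Let $\varepsilon>0$, and let $k$ be large in terms of $\varepsilon$. Suppose that $t$ is even, that $\varepsilon k\le t\le4k$, that $\Delta_t\ge\varepsilon k$, and that $\Delta_t+t/2\ge(1+\varepsilon)k$. Then
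\[
\Delta_{t-2}-\Delta_t\ge\psi(\Delta_t/k)-\varepsilon.
\]
\end{theorem}

The proof occupies this section. Suppose that the theorem fails for a sequence of pairs $(k,t)$ with $k\to\infty$. For each pair apply Lemma \ref{lem4.1}, with $1/k$ in place of $\varepsilon$, with $\eta\le k^{-4}$, and with $P$ large in terms of $k$ and $\eta$. Pass to a subsequence on which $t/k$, $\Delta_t/k$ and the number $b$ converge, and call the limits $s$, $h$ and $b$. Then $s,h>0$, $h+s/2>1$ and $2b<\psi(h)$. Fix $\theta\in(0,h)$ with
\begin{equation}\label{5.1}
\theta+s/2>1,\qquad2b<\psi(\theta),
\end{equation}
and adopt the terminology of \S3. All asymptotic notation now refers to $k\to\infty$.

Put $Z=P^{k(h-1+sb)}$. Suppose that $m\le P^{1/2}$ and that $\B\subseteq\A^*(P,R)$ consists of multiples of $m$. Then Lemma \ref{lem4.1}(a) shows, for every $K>0$, that
\begin{equation}\label{5.2}
\bigl|\{\alpha:|f_\B(\alpha)|\ge KP^{1-b}/m\}\bigr|\le ZP^{o(k)}m^{k(1-h)}K^{-t}.
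\end{equation}

A \emph{configuration of order $r$} consists of the following data, given for infinitely many $k$ in our sequence:
\begin{itemize}
\item a set $\B\subseteq\A^*(P,R)$, and windows $u_1,\dots,u_r$ coprime to all members of $\B$;
\item a set $E\subseteq\mathbb R/\Z$ with $|E|\ge ZP^{-o(k)}$;
\item for each $\alpha\in E$, a product $F(\alpha)=F_1(\alpha)\times\dots\times F_r(\alpha)$ of rich sets with
\[
\E_{\gamma\in F(\alpha)}|f_\B(\alpha+\gamma)|^2\gtrapprox P^{2-2b}.
\]
\end{itemize}
Here $\alpha+\gamma$ abbreviates $\alpha+\gamma_1+\dots+\gamma_r$, and all estimates are uniform in $\alpha$. Lemma \ref{lem4.1}(b) provides a configuration of order $0$. The choices made below are from finite sets and are governed by inequalities between trigonometric polynomials, so they can be made measurably.

\begin{lemma}\label{lem5.2}
Suppose that a configuration of order $r\le2$ exists. Then there is one of order $r+1$ with the following further property. For each $\alpha\in E$, there are functions $\phi,\phi_0,\dots,\phi_r$ bounded by $1$ such that
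\begin{equation}\label{5.3}
\Bigl|\E_{\gamma\in F(\alpha)}\phi(\gamma_1,\dots,\gamma_r)\phi_0(\gamma_{r+1})\prod_{i=1}^r\phi_i(\gamma_i,\gamma_{r+1})\,f_\B(\alpha+\gamma)\Bigr|\gtrapprox P^{1-b}.
\end{equation}
\end{lemma}

Three applications of this lemma give \eqref{5.3} with $r=2$, in contradiction to Lemma \ref{lem3.1}. Theorem \ref{thm5.1} therefore follows from it.

\begin{proof}
Define the \emph{size} of a configuration to be the largest $z$ with $|F(\alpha)|\gtrapprox P^z$ on $E$. Sizes are at most $rJ\delta$, and a diagonal argument shows that their supremum is attained. We start from a configuration of order $r$ and of maximal size.

Choose $\mu\to0$ with $\mu\ge k^{-1/2}$. Let it decrease so slowly that the terms $o(1)$ and $o(k)$ in this configuration and in \eqref{5.2} are $o(\mu)$ and $o(\mu k)$, respectively. Put $M=P^\mu$ and $T=P^{1/k^2}$. Let $\Gamma$ be the product of the groups $u_i^{-k}\Z/\Z$, so that $|\Gamma|=P^{O(1)}$.

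For $x\in\B$ with $x>M$, multiply together the prime factors of $x$ in decreasing order until the product $m(x)$ first exceeds $M$. Write
\begin{equation}\label{5.4}
g_m(\alpha)=\sum_{x\in\B,\ m(x)=m}e(\alpha x^k),\qquad\text{so that}\qquad f_\B=\sum_{M<m\le MR}g_m+O(M).
\end{equation}
Only those $m$ that occur as some $m(x)$ are considered. The function $g_m(\alpha+\cdot)$ on $\Gamma$ depends on $\alpha$ only through $m^k\alpha$. By \eqref{5.2}, used with divisor $1$ and $K=M$, we may discard a negligible part of $E$ and suppose that
\begin{equation}\label{5.5}
|g_m(\alpha+\gamma)|\le P^{1-b}M\qquad\text{for all $\alpha\in E$, $\gamma\in\Gamma$ and $m$}.
\end{equation}

\emph{Step 1: covering $F_i(\alpha)$ by sets that depend on $m^k\alpha$.} This step is empty when $r=0$. It uses a form of dependent random choice (see \cite{FS}). Fix $\alpha$, $m$ and $i$, and let
\[
\Lambda=\{\gamma\in\Gamma:|g_m(\alpha+\gamma)|\ge P^{1-b}M^{-2}\}.
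\]
Regard $\Lambda$ as a bipartite graph, joining the \emph{row} $\gamma_i$ to the \emph{column} formed by the other coordinates. Put $Y=\prod_{l\ne i}F_l(\alpha)$ and $\omega=M^{-6}$. A row in $F_i(\alpha)$ is \emph{heavy} if it has at least $\omega|Y|$ neighbours in $Y$. For a tuple $\mathbf y$ of columns, let $N(\mathbf y)$ be its set of common neighbours in $u_i^{-k}\Z/\Z$, and let $C(\mathbf y)$ be the $\mu^{1/3}$-core of $N(\mathbf y)$.

Let $X$ be a set of at least $\omega|F_i(\alpha)|$ heavy rows. Call a tuple $\mathbf y$ of length $n$ \emph{useful} if $|X\cap N(\mathbf y)|\ge(\omega/2)^n|X|$. By averaging, a useful tuple has at least $\omega|Y|/2$ useful extensions $(\mathbf y,y)$ with $y\in Y$. When $\mathbf y$ is useful and $n=O(\mu^{-1/2})$, it follows from \eqref{3.1} that $C(\mathbf y)$ contains at least half of $X\cap N(\mathbf y)$. In particular, $C(\mathbf y)$ is then non-empty.

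Start from the empty tuple, and pass to a useful extension whenever this reduces $|C(\mathbf y)|$ by a factor of at least $P^{\sqrt\mu}$. The process stops after $O(\mu^{-1/2})$ moves. At that point, each useful extension has
\[
C(\mathbf y,y)\subseteq C(\mathbf y)\cap N(y)\qquad\text{and}\qquad|C(\mathbf y,y)|\ge P^{-\sqrt\mu}|C(\mathbf y)|.
\]
Hence $\Lambda$ has density $P^{-o(1)}$ in $C(\mathbf y)\times Y$. We call $X\cap C(\mathbf y)$ a \emph{piece}, and $C(\mathbf y)$ its \emph{hull}. The piece has $\gtrapprox|F_i(\alpha)|$ elements.

By removing pieces successively, we partition all but at most $\omega|F_i(\alpha)|$ of the heavy rows into $P^{o(1)}$ pieces. Each hull is rich, and is determined by $i$, $m$, $m^k\alpha$ and its tuple $\mathbf y$.

After discarding at most half of $E$, we may suppose that all hulls satisfy
\begin{equation}\label{5.6}
|C(\mathbf y)|\lessapprox|F_i(\alpha)|.
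\end{equation}
For otherwise there is a fixed $c>0$ such that, along a subsequence, half of the points $\alpha$ have a hull larger than $P^c|F_i(\alpha)|$. Fix the most popular $m$ and $i$ among these. Then $g_m$ and the products $C(\mathbf y)\times Y$ form a configuration of order $r$ and of larger size, which is impossible.

\emph{Step 2: choosing a chain.} For each $\alpha\in E$, work in $L^2(F(\alpha))$ with the uniform probability measure. Consider the vectors $g_m(\alpha+\cdot)1_{\mathcal P}$ with label $m$, where $\mathcal P$ runs over the products of $r$ pieces belonging to $m$, one from each coordinate. There are $P^{o(1)}$ such vectors. By \eqref{5.5} and the definition of a heavy row, the part of $g_m$ outside these products has squared norm at most
\[
P^{2-2b}(M^{-4}+2r\omega M^2)\ll P^{2-2b}M^{-4}.
\]
By \eqref{5.4}, the sum of all our vectors thus has norm at least $P^{1-b-o(\mu)}$. This remains true when we restrict to the labels having a suitable least prime factor $\varpi\le R$.

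Apply Lemma \ref{lem4.2} to the restricted family. Here $n\le k^2$, so that $T(2R)^{n+1}=P^{o(\mu)}$. Vectors with a common label have disjoint supports. Hence there is a $\gamma^*\in\Gamma$ with
\begin{equation}\label{5.7}
|g_m(\alpha+\gamma^*)|\ge P^{1-b-o(\mu)}\Pi^{1/2}/m.
\end{equation}
Select one member of $\mathcal J$. Let $\mathcal P(\alpha)$ be its product of pieces, and let $\mathbf y_1,\dots,\mathbf y_r$ be the tuples defining their hulls. The number of possibilities for $m$, the marked chain, $\gamma^*$ and these tuples is $P^{O(\mu^{-1/2})}=P^{o(\mu k)}$. We may therefore suppose that they are the same for all $\alpha\in E$, and that $|E|\ge ZP^{-o(\mu k)}$.

\emph{Step 3: finding rich fibres.} Append $m$ to the chain and subdivide its unlinked steps. This gives divisors $1=e_0\mid e_1\mid\dots\mid e_I=m$, with $I\ll k^2$ and $e_{i+1}/e_i\le TR$. Put $E_i=e_i^kE$. For $i=1,\dots,I$ in turn, classify the points of $E_i$ dyadically by their number of preimages in $E_{i-1}$, and keep the class that carries the largest part of $E$. This removes whole fibres, and so does not disturb the earlier stages. It costs only a factor $(k\log P)^{O(k^2)}$ in measure. Thus we may suppose that every point of $E_i$ has between $N_i$ and $2N_i$ preimages in $E_{i-1}$.

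By \eqref{5.2} and \eqref{5.7}, we have $|E_I|\le ZP^{o(\mu k)}m^{k(1-h)}\Pi^{-t/2}$. Also $|E|\le2^IN_1\cdots N_Im^{-k}|E_I|$. Hence
\begin{equation}\label{5.8}
N_1\cdots N_I\ge m^{kh}\Pi^{t/2}P^{-o(\mu k)}.
\end{equation}

We claim that some linked step begins at a divisor $e_i$ with $(m/e_i)^k>P^{J\delta}$ and
\begin{equation}\label{5.9}
N_{i+1}\cdots N_l\ge(e_l/e_i)^{k\theta}\qquad\text{whenever $l>i$ and $(e_l/e_i)^k\le P^{J\delta}$}.
\end{equation}
If not, traverse the chain from $e_0$ as follows. Within an unlinked step, advance by one place and use $N_{i+1}\le(e_{i+1}/e_i)^k$. At the start of a linked step, advance to an $l$ for which \eqref{5.9} fails. Stop when $(m/e_i)^k\le P^{J\delta}$. This yields
\[
N_1\cdots N_I\le m^{k\theta}\Pi^{k(1-\theta)}P^{J\delta}.
\]
Since $\theta<h$, and $t/2\ge k(1-\theta)$ by \eqref{5.1}, this contradicts \eqref{5.8}.

\emph{Step 4: the new configuration.} Put $d=e_i$, with $i$ as just found. For $1\le j\le J$, let $d_j$ be the largest of the numbers $e_l/d$ $(l\ge i)$ whose $k$th power is at most $P^{j\delta}$. This defines a window $u=d_J$ with $du\mid m$. Since $(TR)^k=P^{o(1)}$, it follows from \eqref{5.9} that every non-empty intersection of $d^kE$ with a coset of $u^{-k}\Z/\Z$ is a translate of a rich set.

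For each $\alpha'\in d^kE$, choose $\alpha\in E$ with $d^k\alpha=\alpha'$. The vector selected for $\alpha$ is linked at $d$. Thus there are a label $m'$ and a product set $\mathcal P'$ with $d\mid m'$, $(m,m')\le dT$ and
\begin{equation}\label{5.10}
\bigl|\E_{\gamma\in F(\alpha)}1_{\mathcal P(\alpha)\cap\mathcal P'}(\gamma)\overline{g_m(\alpha+\gamma)}\,g_{m'}(\alpha+\gamma)\bigr|\gtrapprox P^{2-2b}.
\end{equation}
In each coset keep the points with the most popular $m'$. Put $u_{r+1}=u/(u,m'/d)$, and regard this as a window with divisors $(d_j,u_{r+1})$. Then keep only the most popular coset of $u_{r+1}^{-k}\Z/\Z$. The proportion of points surviving is at least $(MRT^k)^{-1}=P^{-o(1)}$. By \eqref{3.1}, we may further reduce them, by at most a half, to a translate of a rich set. Finally, keep only the cosets belonging to the most popular value of $m'$.

Let $E'$ be the set of all points retained, so that $|E'|\ge ZP^{-o(k)}$. For $\alpha'\in E'$, let $\alpha'+F'_{r+1}(\alpha')$ be the set of retained points in its coset. Put
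\[
\B'=\{x/d:x\in\B,\ m(x)=m'\}.
\]
The numbers $m$ and $m'$ have the same least prime factor $\varpi$, and all prime factors of $x/m'$ are smaller than $\varpi$. Hence the members of $\B'$ are coprime to $u_1,\dots,u_{r+1}$. Also
\[
g_{m'}(\alpha+\gamma)=f_{\B'}(\alpha'+d^k\gamma).
\]

The points $\alpha$ chosen for one coset all have the same value of $m^k\alpha$. They therefore share the function $g_m(\alpha+\cdot)$ and the hulls $C(\mathbf y_1),\dots,C(\mathbf y_r)$. Put $F'_l(\alpha')=d^kC(\mathbf y_l)$ for $l\le r$. These sets are rich because $(d,u_l)=1$. By \eqref{5.6}, we may replace $F(\alpha)$ in \eqref{5.10} by the product of the hulls.

Now average \eqref{5.10} over $\gamma_{r+1}\in F'_{r+1}(\alpha')$, and rescale the first $r$ coordinates by $d^k$. The common function $\overline{g_m}/(P^{1-b}M)$ serves as $\phi$, in view of \eqref{5.5}. The indicator functions of the sides of $\mathcal P(\alpha)\cap\mathcal P'$ serve as $\phi_1,\dots,\phi_r$. A unimodular $\phi_0$ removes the absolute value. This gives \eqref{5.3} for $\B'$, $E'$ and $F'$. By Cauchy's inequality these data form a configuration of order $r+1$.
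\end{proof}

\section{The proof of Theorem 1.3}
We first sum the decrements.

\begin{theorem}\label{thm6.1}
Let $0<h<1$ and $\varepsilon>0$. If $k$ is sufficiently large and $t\ge(\Sigma(h)+\varepsilon)k$ is even, then $\Delta_t\le hk$.
\end{theorem}

\begin{proof}
By monotonicity and \eqref{2.3}, we may suppose that $\varepsilon$ is small and $t\le4k$. Write $h_v=\Delta_v/k$, suppose that $h_t>h$, and let $\varepsilon'$ be small in terms of $h$ and $\varepsilon$. Let $t_0\le t$ be the largest even number with $\Delta_{t_0}+t_0/2<(1+\varepsilon')k$. Then $t_0\ge\varepsilon'k$, and since $\psi\le1$ we have
\[
\Sigma(h_{t_0})\ge2(1-h_{t_0})>t_0/k-2\varepsilon'.
\]
For even $v\in(t_0,t]$, Theorem \ref{thm5.1} gives $h_{v-2}-h_v\ge(\psi(h_v)-\varepsilon')/k$. As $\psi$ is positive and uniformly continuous on $[h,1]$, it follows that
\[
\Sigma(h_v)-\Sigma(h_{v-2})\ge(2-O_h(\varepsilon'))/k.
\]
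Summation gives $\Sigma(h)\ge t/k-O_h(\varepsilon')$, a contradiction.
\end{proof}

In view of \eqref{2.3}, this proves the first two assertions of Theorem \ref{thm1.3}. The third requires a decrement that is valid when $\Delta_t/k$ is very small. A cruder argument suffices here, and we adapt that of Chow and Dietmann \cite{CD}.

\begin{lemma}\label{lem6.2}
Let $k$ be large, let $t\ge3k$ be even, and suppose that $h=\Delta_t/k$ lies in $[k^{-2},2^{-10}]$. Then $\Delta_{t-2}-\Delta_t\ge\frac12h^{9/10}$.
\end{lemma}

\begin{proof}
Now $k$ and $t$ are fixed. Letting $\varepsilon$ and $\eta$ tend to zero in Lemma \ref{lem4.1}, we obtain a sequence $P\to\infty$ with $R=P^{o(1)}$. We may suppose that the numbers $b$ converge, and we denote the limit by $b$. Put $A=h^{-1/10}$, so that $2\le A\le k^{1/5}$. It suffices to derive a contradiction from $b<hA/4$.

Write $f=f_{\A^*(P,R)}$, $V=P^{1-b}$ and $M=P^{A/k}$. If $\B\subseteq\A^*(P,R)$ consists of multiples of a number $w\le MR$, then
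\begin{equation}\label{6.1}
\|f_\B\|_t\lessapprox V|E|^{1/t}w^{-\lambda/t},\qquad\text{where }\lambda=t-k+\Delta_t\ge2t/3.
\end{equation}
Define $g_m$ as in \eqref{5.4}, with $\B=\A^*(P,R)$. Let $f_w$ and $f_{m,l}$ be the parts of $f$ with $w\mid x$ and with $(x,m)=l$, respectively. On $E$ we have $|f|^2\le2|\sum_mg_m\overline f|$. By \eqref{4.1},
\[
\sum_m\sum_{l>T}g_m\overline{f_{m,l}}=\sum_{w>T}\nu(w)\Bigl(\sum_{m\equiv0\,(w)}g_m\Bigr)\overline{f_w}.
\]
By \eqref{6.1} and H\"older's inequality, the integral of the modulus of this over $E$ is $\lessapprox V^2|E|T^{-1/4}$. This is negligible for a suitable $T=P^{o(1)}$. Hence, for some $m$ and some $l\le T$,
\[
\int_E|g_mf_{m,l}|\,\mathrm d\alpha\gtrapprox V^2|E|/M.
\]

After a dyadic dissection, the same bound holds for the integral over a subset $E'$ on which $|g_m|\asymp KV/M$ and $|f_{m,l}|\gtrapprox V/K$, for some $K$. H\"older's inequality and \eqref{6.1} give $K(|E'|/|E|)^{1-1/t}\gtrapprox1$. Thus $K\gtrapprox1$ and $|E'|\gtrapprox K^{-2}|E|$. On the other hand, \eqref{6.1} applied to $g_m$ gives $|m^kE'|\lessapprox|E|M^{k-\Delta_t}K^{-t}$. Put $u=m/l$. Since $l^k=P^{o(1)}$, some coset of $u^{-k}\Z/\Z$ contains $N$ points $\alpha_1,\dots,\alpha_N$ of $E'$, where
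\begin{equation}\label{6.2}
N\gtrapprox M^{\Delta_t}K^{t-2}.
\end{equation}
In particular $K\lessapprox M$, because $N\le m^k$.

Cauchy's inequality now yields
\[
(NV/K)^2\lessapprox P\sum_{i,j\le N}\Bigl|\sum_{x\le P,\ (x,u)=1}e((\alpha_i-\alpha_j)x^k)\Bigr|.
\]
If the denominator $q$ of $\alpha_i-\alpha_j$ divides $u$, then the inner sum is $\lessapprox Pq^{-1/2}$, by the bound for Gauss sums to prime moduli. For given $i$ and $q$ there are at most $\min\{q,N\}$ such $j$. For the other pairs we use Lemma \ref{lem2.1}. Thus
\[
(KP^b)^{-2}\lessapprox N^{-1/2}+M^2P^{-\sigma(A)}.
\]
The last term is negligible, since $2b+4A/k<1/(4A^2)\le\sigma(A)$. Hence $N\lessapprox K^4P^{4b}$. Comparison with \eqref{6.2} gives $hA\le4b$, which is the required contradiction.
\end{proof}

Fix a small $h>0$. By Theorem \ref{thm6.1} and \eqref{2.3}, we have $\Delta_t\le hk$ for even $t\ge3.9474k$. By Lemma \ref{lem6.2}, for each $x\le h$ there are at most $1+2kx^{1/10}$ such $t$ with $\max\{x/2,k^{-2}\}<\Delta_t/k\le x$. Summing dyadically, we find that $\Delta_t\le1/k$ after $O(kh^{1/10}+\log k)$ further steps, with an absolute implied constant. When $h$ is small enough, this proves the last assertion of Theorem \ref{thm1.3}.

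\section{The fractional part of $\alpha n^k$}
Theorem \ref{thm1.1} follows from Theorem \ref{thm1.3} and the next result, with $c=3.949$ and $c'=3.95$. Under the main conjecture, one could take any $c'>2$.

\begin{theorem}\label{thm7.1}
Let $2\le c<c'$, and let $k$ be large in terms of $c$ and $c'$. Suppose that $\Delta_t\le1$ for some even $t\le ck$. Then, for irrational $\alpha$ and real $\beta$, there are infinitely many $n$ with $\|\alpha n^k-\beta\|<n^{-1/(c'k)}$.
\end{theorem}

\begin{proof}
Put $\rho=1/(c'k)$, and fix $\delta>0$ with $(1+\delta)c/c'+3\delta<1$. Let $q$ be the denominator of a convergent to $\alpha$, and put $U=(q/2)^{1/k}$. We show that for large $q$ there is a solution with $U/2<n\le U^2$. Suppose that there is none.

The set
\[
\Omega=\{\alpha u^k\bmod1:U/2<u\le U\}
\]
has $\gg U$ elements, any two at least $1/(2q)$ apart. For $\xi\in\Omega$ and $1\le v\le V\le U$, we have
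\begin{equation}\label{7.1}
\|\xi v^k-\beta\|\ge(UV)^{-\rho}.
\end{equation}
We use the following standard fact \cite[Theorem 2.2]{B}. If $H$ is a natural number and $\|x_j\|\ge1/H$ for $1\le j\le N$, then
\begin{equation}\label{7.2}
\sum_{h\le H}\Bigl|\sum_{j\le N}e(hx_j)\Bigr|\ge N/6.
\end{equation}

We first cover $\Omega$ at a coarse scale. Put $V_0=U^\delta$ and $H_0=\lceil2(UV_0)^\rho\rceil$. Let $\Omega'$ be the set of points within $V_0^{-k}/H_0$ of $\Omega$. By \eqref{7.1}, we have $\|\xi v^k-\beta\|\ge1/H_0$ for $\xi\in\Omega'$ and $v\le V_0$. For small fixed $\eta$, it follows from \eqref{7.2} that
\[
\sum_{h\le H_0}|f(h\xi;V_0,V_0^\eta)|\gg V_0\qquad(\xi\in\Omega').
\]
By Minkowski's inequality and the hypothesis on $\Delta_t$, this gives $|\Omega'|\ll H_0^tV_0^{2-k}$. Hence $\Omega$ is covered by
\begin{equation}\label{7.3}
O(H_0^{t+1}V_0^2)=O(U^{1-\delta})
\end{equation}
intervals of length $V_0^{-k}$.

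We next show that each of these intervals contains few points. Put $A=8/\delta^2$ and $H=\lceil U^{2\rho}\rceil$. Let $V_0\le V\le U$, and write $S(\gamma)=\sum_{V/2<v\le V}e(\gamma v^k)$. The Kusmin--Landau inequality and van der Corput's derivative tests, of orders at most $A+3$, give
\begin{equation}\label{7.4}
S(\gamma)\ll V(|\gamma|V^k)^{-1}+V^{1-\kappa}\qquad(1\le|\gamma|V^k\le V^{A+1}).
\end{equation}
Here $\kappa>0$ depends only on $A$.

Suppose that $N$ points of $\Omega$ lie in an interval of length $V^{A-k}$ and are $V^{-k}$-separated. By \eqref{7.1} and \eqref{7.2}, there are an $h\le H$ and $N'\ge N/H$ of these points $\xi_i$ with $|S(h\xi_i)|\gg V/H$. As $k$ is large, we have $H\le V$. Cauchy's inequality and \eqref{7.4} therefore give
\[
(N'V/H)^2\ll V\sum_{i,j}|S(h(\xi_i-\xi_j))|\ll V^2(N'\log U+N'^2V^{-\kappa}).
\]
Again because $k$ is large, we have $H^2=o(V^\kappa)$. Thus $N\ll H^3\log U\ll U^{7\rho}$. The part of $\Omega$ in any interval of length $V^{A-k}$ is consequently covered by $O(U^{7\rho})$ intervals of length $V^{-k}$.

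Apply this successively with $V=V_j=\min\{U,V_0U^{j\delta A/k}\}$, noting that $V_{j-1}^{-k}\le V_j^{A-k}$. After at most $k/(\delta A)+1$ steps we reach intervals of length $U^{-k}=2/q$, each of which contains $O(1)$ points of $\Omega$. For large $k$ we have
\[
7\rho\Bigl(\frac k{\delta A}+1\Bigr)\le\frac4{\delta A}=\frac\delta2.
\]
Together with \eqref{7.3}, this shows that $|\Omega|\ll U^{1-\delta/2}$. That is false for large $q$, and the theorem follows.
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm1.2}]
Let $t_1$ and $t_2$ be the least even integers that are at least $1.627k$ and $3.948k$, respectively. For real $t>0$, let $\Delta'_t$ equal $k$ for $t<t_1$, equal $k/4$ for $t_1\le t<t_2$, and equal $1/k$ for $t\ge t_2$. By Theorem \ref{thm1.3}, orthogonality and the trivial estimate, these exponents are admissible uniformly for sums with bounded weights.

Define $\tau$ by \eqref{1.1} with $\Delta'_t$ in place of $\Delta_t$, and put
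\[
\frac1{\sigma^*}=\inf_{t>k+1}\Bigl(t+\frac{1+\Delta'_t}{2\tau}\Bigr),\qquad\lambda=1-\frac{\sigma^*}{2\tau}.
\]
When $1/2<\lambda<1$, it follows from \cite[Theorem 3.3]{BW} that $f(\alpha;P,R)\ll P^{1-\sigma^*+\varepsilon}$ on $\mathfrak n$, provided that $R\le P^\eta$ with $\eta$ small. The deduction in \cite[\S5]{BW}, which needs only $\tau\le1/(4k)$ in addition, then gives $\min_{n\le N}\|\alpha n^k\|\ll N^{\varepsilon-\sigma^*}$ uniformly in $\alpha$.

In our case $\tau=k/(2t_1^2)$, and so
\[
1/\sigma^*=(3.948+1.627^2)k+O(1)<6.596k.
\]
Moreover $0.59<\lambda<0.6$ for large $k$. Both conclusions follow.
\end{proof}

\end{document}
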